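# A greatest contact manifold in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every odd dimension there is a closed contact manifold to which every closed contact manifold of that dimension is Weinstein cobordant. Thus the exact and Weinstein cobordism posets have greatest elements, and the Weinstein fillings of one contact manifold contain every Weinstein domain as a subdomain.

## 1. Introduction

Write $Y\preceq Y'$ if there is a Weinstein cobordism with negative end $Y$ and positive end $Y'$. Moreno and Zhou [MZ] study this relation and its exact analogue as measures of contact complexity, and find infinite strictly increasing chains in every dimension. The bottom of the order is understood: overtwisted manifolds are least, up to topological obstructions [EH, EM]. The best previous results about the top were these.

- Bowden, Crowley and Stipsicz [BCS] found a greatest element for the topological analogue of $\preceq$ on almost contact manifolds.
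- Lazarev [La] proved that every *finite* set of contact manifolds of a given dimension has an upper bound.
- Baykur and Van Horn-Morris [BV] found contact 3-manifolds with arbitrarily large Stein fillings. In higher dimensions there are manifolds with infinitely many fillings [Ob, Zh], but I know of no earlier example with unbounded Betti numbers.

**Theorem A.** *For every $n\ge1$ there is a closed connected contact manifold $Y_{\max}$ of dimension $2n+1$ such that $Y\preceq Y_{\max}$ for every closed contact manifold $Y$ of dimension $2n+1$.*

To my knowledge this is new in every dimension, even for exact cobordisms.

**Corollary B.**

1. *Every Weinstein domain of dimension $2n+2$ is a subdomain of a Weinstein filling of $Y_{\max}$. These fillings have unbounded middle Betti number and unbounded Euler characteristic.*
2. *Every invariant that is monotone under exact or Weinstein cobordism attains a greatest value in each dimension. In particular, every real-valued monotone invariant is bounded above.*
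3. *There is an $N$ such that every Brieskorn 3-manifold $\Sigma(p,q,r)$ with $p,q,r\ge N$, with its standard contact structure, is greatest. Any two of these are Weinstein cobordant in both directions.*

The proof is an infinite descent inside an induction on dimension. We show that the $m$-fold cyclic cover of a fillable manifold lies below the boundary of $V\times\Sigma$, where $V$ is fixed and the surface $\Sigma$ has genus $O(m)$. Using a greatest element in the previous dimension, we show that this boundary lies below a cyclic cover of degree $O(\log m)$ of another fixed manifold. Finally, we construct one manifold whose abelian covers are cofinal. Its large covers then lie below its smaller ones.

Using commutators to produce fillings follows [BV]. Saving genus by treating disjoint copies simultaneously is inspired by [Ko].

## 2. Tools

Contact manifolds are compact, cooriented, possibly disconnected, and closed unless a boundary is mentioned. Weinstein cobordisms may have 0-handles. See [CE] for background.

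A manifold *over $T^k$* is a manifold with a continuous map to the torus $T^k$. We say $Y\preceq Y'$ over $T^k$ if the two maps extend over a Weinstein cobordism. We call $Y$ *fillable over $T^k$* if $\emptyset\preceq Y$ over $T^k$. For manifolds with boundary, $M\preceq M'$ *rel boundary* means that all handles, contactomorphisms and homotopies of maps are supported in the interior.

We use two facts repeatedly. If $Y'$ is fillable, then $Y\preceq Y\sqcup Y'$. A finite cover of a Weinstein cobordism is a Weinstein cobordism.

The statement we prove by induction is the following.

**Theorem C.** *For all $n,k\ge0$ there is a contact manifold $B^{2n+1}$, fillable over $T^k$, such that $Y\preceq B$ over $T^k$ for every $Y^{2n+1}$ fillable over $T^k$.*

In Sections 2–4, $n\ge1$ and everything is over a fixed $T^k$ unless stated otherwise. An *enlargement* of a Weinstein domain is the result of attaching a Weinstein cobordism to its boundary.

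### 2.1. Convex hypersurfaces and open books

An open book is *strongly Weinstein* if all its pages are Weinstein, with birth–death critical points allowed. We use three results from the preprints [BCHH] and [BHH]. In dimension three they are the classical results of Giroux and of Honda–Kazez–Matić.

**(C1)** Every closed hypersurface in a contact manifold can be $C^0$-approximated by a convex hypersurface whose positive and negative regions are Weinstein [BCHH]. Such a hypersurface is called *Weinstein convex*.

**(C2)** Every compact contact manifold with Weinstein convex boundary is supported by a strongly Weinstein partial open book [BCHH; BHH, §1.2].

**(C3)** Any two strongly Weinstein open books of a closed contact manifold are related by positive stabilizations, destabilizations, conjugations and Weinstein homotopies [BHH, §1.1].

Let $F^{2n}$ be a Weinstein domain with completion $(\widehat F,\lambda)$. A *copy of $F$* in a contact manifold is a contact embedding of a neighborhood of $F\times\{0\}\subset(\widehat F\times\mathbb R,\,dz+\lambda)$.

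**Lemma 1.** *Every copy of $F$ in a closed contact manifold extends to a page $V$ of a strongly Weinstein open book, where $V$ is an enlargement of $F$.*

*Proof.* Remove $F\times[-\epsilon,\epsilon]$ with rounded corners. The complement has Weinstein convex boundary, both halves of which are $F$. Apply (C2). The partial open book consists of full pages $V$ for half of the circle and partial pages, which are Weinstein cobordisms, for the other half. The two halves of the boundary are the subdomains of the first and last full page that the partial pages leave uncovered. Putting $F\times[-\epsilon,\epsilon]$ back fills in the missing subdomain of each partial page. ∎

### 2.2. Liouville sums and exchange

Near $\partial F$ write $\lambda=r\alpha_F$ and put $u=1/r$. The contact structure is then $\ker(\alpha_F+u\,dz)$, and $F\times\{0\}$ is the slit $\{u\ge1,\ z=0\}$.

Suppose $M$ contains two disjoint copies of $F$ with the same map to $T^k$. The *sum along $F$* is obtained by cutting along both copies and regluing crosswise. Near $\partial F$ this produces the product of $\partial F$ with a branched double cover of a disc in the $(u,z)$-plane. There we use the form $\alpha_F+\mu$, where $d\mu>0$ and $\mu$ is the pullback of $u\,dz$ away from the branch point. Such forms $\mu$ make up a nonempty convex set.

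This is Avdek's Liouville connected sum, in its branched cover description. It is realized by a Weinstein cobordism with one $(i+1)$-handle for each $i$-handle of $F$ [Av, Theorems 1.8 and 1.20]. Hence:

**(L)** $M\preceq(\text{sum along }F)$. If the two copies extend to disjoint copies of an enlargement $F'$, then $(\text{sum along }F)\preceq(\text{sum along }F')$.

Let $S$ be a closed Weinstein convex hypersurface. It has a neighborhood $S\times(-\epsilon,\epsilon)$ with a $t$-invariant contact form $\beta+u\,dt$. Near the dividing set $\Gamma=\{u=0\}$, we may take $u$ as a coordinate and normalize the form to $\alpha_\Gamma+u\,dt$. For small $\delta>0$, the sets $F_\pm=\{\pm u\ge\delta\}$, with the forms $\beta/|u|$, are copies of Weinstein domains.

**Lemma 2 (exchange).** *Suppose $M$ contains two disjoint copies of a neighborhood of $S$, with the same map to $T^k$. Let $M'$ be obtained by cutting along both copies of $S$ and regluing crosswise. Then the sum of $M$ along $F_+$ is contactomorphic, over $T^k$ and rel boundary, to the sum of $M'$ along $F_-$.*

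*Proof.* The first manifold is $M$ reglued crosswise along $\{u\ge\delta,\ t=0\}$. In the second, the sum undoes the regluing along $F_-$, so it is $M$ reglued crosswise along $\{u\ge-\delta,\ t=0\}$. They differ only in the position of the branch point in the $(u,t)$-plane. Slide that point from $(\delta,0)$ to $(-\delta,0)$ and apply Gray stability. Throughout, the map to $T^k$ is pulled back from $S\times(-\epsilon,\epsilon)$. ∎

The lemma is local, so it applies to several disjoint pairs at once.

### 2.3. Spinal open books

Let $(B^{2n-1},\alpha)$ be closed, and let $\Sigma_g$ be the surface of genus $g$ with one boundary circle $\mathbb R/\mathbb Z$. For $p>0$ define the *spine*
$$\mathcal B_g(p)=(B\times\Sigma_g,\ \alpha+\mu).$$
Here $d\mu>0$, and $\mu=u\,d\theta$ near the boundary, with $u$ increasing outward to $p$. By convexity and Gray stability, the spine is independent of $\mu$ rel boundary.

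An *interface of level $p$* is a hypersurface $\{u=p\}$ with a collar on which the contact structure is $\ker(\alpha+u\,d\theta)$. On spines and these collars, the map to $T^k$ is pulled back from $B$.

Let $(V,\lambda)$ be a Weinstein domain with boundary $(B,\alpha)$. Define the *paper*
$$V\times S^1_p=(V\times\mathbb R/\mathbb Z,\ \lambda+p\,d\theta).$$
Where $\lambda=r\alpha$, its contact structure is $\ker(\alpha+u\,d\theta)$ with $u=p/r$. So it glues to the spine along an interface, giving
$$Z(V,g)=(V\times S^1_p)\cup\mathcal B_g(p)=\partial(V\times\Sigma_g).$$
This manifold is fillable and does not depend on $p$.

Let $G(V)$ be the group of isotopy classes of compactly supported symplectomorphisms $a$ of $\widehat V$ such that

- $a^*\lambda-\lambda=dh$ with $h$ compactly supported, and
- $a$ preserves the map to $T^k$ up to compactly supported homotopy.

For $n\ge2$ both conditions are automatic, since $H^1_c(\widehat V)=0$. For $n=1$, $G(V)$ is a subgroup of the mapping class group. An enlargement induces a homomorphism $G(V)\to G(V')$.

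Replacing the paper by the mapping torus of $\psi\in G(V)$, with $p$ large, gives a manifold $Z(V,g,\psi)$. For $g=0$ it is the open book $(V,\psi)$. We need three properties.

**(Z1)** If $V'$ enlarges $V$, then $Z(V,g,\psi)\preceq Z(V',g,\psi)$, by a cobordism that is trivial over the paper of $V$.

Indeed, attach $(V'\setminus\operatorname{int}V)\times\Sigma_g$ along the spine. Its Weinstein handles are the products of the handles of the two factors.

**(Z2)** The sum of $Z(V,0,\psi)\sqcup Z(V,0,\psi')$ along a page of each is $Z(V,0,\psi\psi')$.

Indeed, a page extended slightly into the spine is a copy of $V$. Summing along two pages attaches a band to the surface factor of the spine and reconnects the paper.

**(Z3)** $Z(V,g,\psi)\preceq Z(V,g+1,\psi\,aba^{-1}b^{-1})$ for all $a,b\in G(V)$.

For large $p$, a page can be reparametrized by $a$ using the contactomorphism $(x,\theta)\mapsto(a(x),\theta-h(x)/p)$. Sum along two pages, one of them reparametrized by $a$. This splits the paper into the mapping tori of $\psi a$ and $a^{-1}$. Now sum along a page of each, one of them reparametrized by $b$. This joins them into the mapping torus of $\psi aba^{-1}b^{-1}$. The two bands raise the genus by one.

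## 3. Monodromies are stably torsion modulo commutators

Lazarev [La] asked whether his multiple fillings give relations in symplectic mapping class groups. By (C3) they do, and we need the following consequence.

**Proposition 3.** *There is an integer $d\ge1$, depending only on $n$, with the following property. If $(V,\psi)$ is a strongly Weinstein open book of a manifold fillable over $T^k$, then $\psi^d$ is a product of commutators in $G(V')$ for some enlargement $V'$ of $V$.*

*Proof.* Call a Dehn twist $\tau_L\in G(V)$ *good* if some Lagrangian disc with Legendrian boundary in $\partial V$ meets $L$ transversely in exactly one point. The twist added in a stabilization is good, by the cocore of the new handle.

Isotropic submanifolds of a contact manifold can be made disjoint by general position. Hence any two enlargements of $V$ have a common enlargement [La, Theorem 1.1], and good twists stay good under enlargement.

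*Any two good twists become conjugate after an enlargement.* Add a disjoint $D^*S^n$ with constant map to $T^k$ and zero section $L_0$. Let $\tau_L$ be good, with disc $\Delta$. Attach a 1-handle to form the boundary connected sum of $\Delta$ and a cotangent fiber of $L_0$. Then attach an $n$-handle along the boundary of this disc. We obtain a Lagrangian sphere $L_1$ meeting each of $L$ and $L_0$ once. If $n=1$, extend the map to $T^k$ over the handles so that it is null-homotopic on $L_1$. The braid relations make $\tau_L$, $\tau_{L_1}$ and $\tau_{L_0}$ conjugate. Repeat this for the second twist.

Say that $\psi$ *has exponent $e$* if, in some enlargement, it equals $\tau^e$ modulo commutators for a good twist $\tau$. By the preceding paragraphs, the set of exponents is unchanged by enlargement, and multiplying by a good twist shifts it by one. A stabilization changes $\chi(V)$ by $(-1)^n$. So by (C3) the set
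$$I(Y)=\{e-(-1)^n\chi(V):\ \psi\text{ has exponent }e\}$$
is the same for all strongly Weinstein open books $(V,\psi)$ of $Y$.

*If $W$ is a Weinstein domain over $T^k$, then $(-1)^{n+1}\chi(W)\in I(\partial W)$.* If $W$ is subcritical, it is deformation equivalent to a product $V\times D^2$ [CE], and the open book $(V,\mathrm{id})$ proves the claim.

Now attach a critical handle. By Lemma 1, a neighborhood $D^*S^n$ of its attaching sphere is a subdomain of a page. The surgery multiplies the monodromy by the twist $\tau$ in this sphere, which is good. The new open book is again strongly Weinstein, because the product $D^*S^n\times[-\epsilon,\epsilon]$ has been replaced by the pages of the open book $(D^*S^n,\tau)$ of the standard sphere. Both the exponent and $(-1)^{n+1}\chi(W)$ increase by one. The claim follows by induction on the number of critical handles.

Some contact manifold of dimension $2n+1$ has Weinstein fillings with different Euler characteristics. For $n=1$, take the universally tight $L(4,1)$. For $n\ge2$, [La, Corollary 1.11] gives a contact sphere with two Weinstein fillings that are not homotopy equivalent. These have the homotopy types of wedges of $(n+1)$-spheres, so their Euler characteristics differ.

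Give these fillings constant maps to $T^k$, and let $d>0$ be the difference of their Euler characteristics. By the claim, one monodromy has two exponents differing by $d$. So $\tau^d$ is a product of commutators for a good twist $\tau$ in some domain $V_0$.

Finally, let $(V,\psi)$ be as in the statement. By the claim, $\psi$ has an exponent $e$. In a suitable enlargement of $V\sqcup V_0$ we get $\psi^d\equiv\tau^{ed}\equiv1$ modulo commutators. ∎

For $Y$ over $T^k\times S^1$, let $Y[m]$ be the $m$-fold cyclic cover pulled back from the last factor.

**Proposition 4.** *Let $Y^{2n+1}$ be fillable over $T^k\times S^1$. There are a Weinstein domain $V'$ over $T^k$ and an integer $C\ge1$ such that $Y[m]\preceq Z(V',Cm)$ over $T^k$ whenever $d\mid m$.*

*Proof.* By (C1), choose a Weinstein convex hypersurface $S$ approximating a regular level set of $Y\to S^1$. By Lemma 1, extend $F_+\subset S$ to a page of a strongly Weinstein open book $(V,\psi)$.

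Take $m$ copies of $Y$ and small numbers $t_1<\dots<t_{m-1}$. For each $i$, reglue the hypersurfaces $S\times\{t_i\}$ in copies $i$ and $i+1$ crosswise. The product of these transpositions is an $m$-cycle, so the result is $Y[m]$.

By (L) and Lemma 2, $Y[m]$ lies below the sum of the $m$ copies of $Y$ along the corresponding copies of $F_+$. By (L) and (Z2), this sum lies below $Z(V,0,\psi^m)$.

Choose an enlargement $V'$ in which $\psi^{-d}$ is a product of $C$ commutators. Then $\psi^{-m}$ is a product of $Cm$ commutators, allowing trivial ones. By (Z1) and (Z3),
$$Z(V,0,\psi^m)\preceq Z(V',0,\psi^m)\preceq Z(V',Cm).\qquad∎$$

## 4. Compressing genus

Fix $B^{2n-1}$. By Bourgeois [Bo], there are a contact form $\alpha$ and functions $f,f'$ on $B$ such that $\alpha+f\,dx+f'\,dy$ is contact on $B\times T^2$. For a circle, use cosine and sine. Write the volume form of this contact form as
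$$n\,w\ \alpha\wedge(d\alpha)^{n-1}\wedge dx\wedge dy .$$
After changing the sign of $f'$ on some components, $w\ge\kappa$ for a constant $\kappa>0$. We use this $\alpha$ for all spines.

In a spine, levels increase outward by Stokes' theorem. The next lemma spends one handle to reset the level.

**Lemma 5.** *Let $P$ be the surface of genus one with three boundary circles. For every $c>0$ there are $p>0$ and a contact manifold $K=B\times P$, bounded by one outer interface of level $p/c$ and two inner interfaces of level $p$, such that for all $m\ge0$*
$$K\cup\mathcal B_m(p)\cup\mathcal B_m(p)\ \cong\ \mathcal B_{2m+1}(p/c)\quad\text{rel boundary}.$$

*Proof.* Choose closed 1-forms $\eta,\eta'$ on $P$, supported near two interior curves that meet once, with $\eta\wedge\eta'\ge0$ and $\int\eta\wedge\eta'=1$.

Choose a 1-form $\mu$ on $P$ equal to $u\,d\theta$ near the boundary, as follows. At the outer circle, $u$ increases outward to $\kappa/(2c)$. At the two inner circles, $u$ increases into $P$ from $\kappa/2$. Then $\int_Pd\mu=\kappa/(2c)-\kappa$, so we can arrange that
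$$d\mu+\kappa\,\eta\wedge\eta'>0 .$$
The form $\beta_\epsilon=\alpha+\epsilon(f\eta+f'\eta')+\epsilon^2\mu$ satisfies
$$\beta_\epsilon\wedge(d\beta_\epsilon)^n=n\epsilon^2\,\alpha\wedge(d\alpha)^{n-1}\wedge\big(w\,\eta\wedge\eta'+d\mu+O(\epsilon)\big).$$
So it is contact for $0<\epsilon\le\epsilon_0$, for some $\epsilon_0>0$. Put $K=(B\times P,\beta_{\epsilon_0})$ and $p=\epsilon_0^2\kappa/2$.

Now fix $m$ and attach two copies of $\Sigma_m$ to $P$. Extend $\mu$ over them as a Liouville form, and extend $\eta,\eta'$ by zero. Then $\beta_\epsilon$ is contact on $B\times\Sigma_{2m+1}$ for $0<\epsilon\le\epsilon_0$.

Choose $\nu$ on $\Sigma_{2m+1}$ with $d\nu=\kappa\,\eta\wedge\eta'$ and $\nu=\kappa\,d\theta$ near the boundary. First decrease $\epsilon$ from $\epsilon_0$ to a very small value. Then follow the path
$$\alpha+t\epsilon(f\eta+f'\eta')+\epsilon^2\big(\mu+(1-t^2)\nu\big)$$
from $t=1$ to $t=0$. The leading term in the contact condition is
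$$\big(t^2w+(1-t^2)\kappa\big)\,\eta\wedge\eta'+d\mu>0,$$
so these forms are contact for small $\epsilon$.

Along the whole deformation the boundary is an interface, and its level is at most $p/c$ if the final $\epsilon$ is small enough. Attach a standard collar to bring the level up to $p/c$. The deformation ends at $\mathcal B_{2m+1}(p/c)$, and Gray stability finishes the proof. ∎

**Lemma 6 (halving).** *Suppose $B$ is fillable and $B\sqcup B\preceq B$. There are $q>0$ and a contact manifold $E$, bounded by an outer and an inner interface of level $q$, such that for all $m\ge0$*
$$\mathcal B_{2m+1}(q)\ \preceq\ E\cup\mathcal B_m(q)\quad\text{rel boundary}.$$

*Proof.* Let $H$ be a Weinstein domain with boundary $(B,\alpha)$, and let $H^+=\{r\le2\}\subset\widehat H$. By hypothesis, $H^+\sqcup H^+$ has an enlargement $H'$ with boundary $B$. After adding a piece of the symplectization, its boundary form is $c\alpha$ for a constant $c$. Take $p$ and $K$ from Lemma 5, and put $q=p/c$.

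By (C1), fix a Weinstein convex hypersurface $S$ approximating the interface of level $p$ inside a thin collar. By Lemma 5, and because $Z(H,0)$ is fillable,
$$\mathcal B_{2m+1}(q)\ \preceq\ \big(K\cup\mathcal B_m(p)\cup\mathcal B_m(p)\big)\sqcup Z(H,0)\sqcup Z(H,0).$$

Pair each inner interface of $K$ with the interface in one copy of $Z(H,0)=(H\times S^1_p)\cup\mathcal B_0(p)$. Regluing crosswise along these two pairs of copies of $S$ gives
$$K_0\sqcup Z(H,m)\sqcup Z(H,m),\qquad\text{where }K_0=K\cup\mathcal B_0(p)\cup\mathcal B_0(p).$$
By (L) and Lemma 2, $\mathcal B_{2m+1}(q)$ lies below the sum of this manifold along two pairs of copies of $F_-$.

In each $Z(H,m)=Z(H^+,m)$, the copy of $F_-$ lies in the interior of the paper $H^+\times S^1_p$, in a position independent of $m$. By (Z1) there is a cobordism, trivial over these two papers, from $Z(H,m)\sqcup Z(H,m)$ to
$$Z(H',m)=(H'\times S^1_p)\cup\mathcal B_m(q).$$
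The level here is $q$ because $\ker(c\alpha+\mu)=\ker(\alpha+\mu/c)$. The cobordism is trivial near the copies of $F_-$, so it induces a cobordism between the sums.

Define $E$ to be the sum of $K_0\sqcup(H'\times S^1_p)$ along the two pairs of copies of $F_-$. It does not depend on $m$, and the positive end of our cobordism is $E\cup\mathcal B_m(q)$. ∎

**Proposition 7.** *Assume Theorem C in dimension $2n-1$ for $T^k$. Let $Y^{2n+1}$ be fillable over $T^k\times S^1$. There are a manifold $Q$, fillable over $T^k\times S^1$, and a constant $C$ such that*
$$Y[m]\preceq Q[j]\ \text{ over }T^k\qquad\text{whenever }d\mid m\text{ and }2^j>Cm .$$

*Proof.* Let $B^{2n-1}$ be given by Theorem C. Then $B\sqcup B\preceq B$, so Lemma 6 applies. Enlarge the domain of Proposition 4 to a domain $V$ with boundary $B$, normalized so that the boundary form is $\alpha$. By (Z1), (Z3) and $j$ applications of Lemma 6,
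$$Y[m]\preceq Z(V,Cm)\preceq Z(V,2^j-1)\preceq X_j:=(V\times S^1_q)\cup\underbrace{E\cup\dots\cup E}_{j}\cup\,\mathcal B_0(q).$$
Both $X_0=Z(V,0)$ and $X_1\succeq Z(V,1)$ are fillable.

The manifold $X_1$ has two interfaces of level $q$, one on each side of $E$. Approximate both by the same Weinstein convex hypersurface $S'$, with positive part $F'_+$. Let $Q$ be the sum of $X_1$ along these two copies of $F'_+$. It is filled by a filling of $X_1$ together with the handle of the sum. Map this filling to $S^1$, constantly off the handle and once around the circle along it. Then $Q[j]$ consists of $j$ copies of $X_1$ summed cyclically, with the inner copy of $F'_+$ in each paired with the outer copy in the next.

Omit one of these $j$ sums to get a chain. By (L), the chain lies below $Q[j]$. If we instead reglue crosswise along the corresponding $j-1$ pairs of copies of $S'$, we obtain the disjoint union of $X_j$ and $j-1$ copies of $X_0$. By Lemma 2,
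$$X_j\ \preceq\ X_j\sqcup X_0\sqcup\dots\sqcup X_0\ \preceq\ \text{the chain}\ \preceq\ Q[j].\qquad∎$$

## 5. A cofinal family of covers

Put $\ell=n+1$ and $D=2\ell+1$. For $U$ over $T^k\times T^D$, let $U^{(N)}$ be its pullback under multiplication by $N$ on $T^D$, equipped with the lifted map to $T^k\times T^D$. Then $(U^{(N)})^{(j)}=U^{(Nj)}$.

**Proposition 8.** *There is a manifold $U^{2n+1}$, fillable over $T^k\times T^D$, with the following property. If $Y^{2n+1}$ is fillable over $T^k\times T^D$, then $Y\preceq U^{(N)}$ over $T^k\times T^D$ for all sufficiently large $N$.*

We use Cartan's Theorem B and the Oka–Grauert principle [Fo]. We also use that every continuous map from an $\ell$-dimensional Stein manifold to $(\mathbb C^*)^{2\ell+1}$ is homotopic to a proper holomorphic embedding. This is the main theorem of [AFRW], which applies because complex tori $(\mathbb C^*)^D$ have the volume density property [Va].

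*Proof.* **Construction of $U$.** Let $A=GL_{2\ell}(\mathbb C)/(GL_\ell\times GL_\ell)$ be the affine variety of splittings $\mathbb C^{2\ell}=\mathcal T\oplus\mathcal T'$. It is homotopy equivalent to a Grassmannian, and every rank $\ell$ bundle on a complex of dimension at most $\ell$ is a pullback of $\mathcal T$. Put
$$M=A\times(\mathbb C^*)^k,\qquad\mathcal E=TM\oplus\mathcal T'\oplus\mathcal O .$$
Choose a finite-dimensional space $\mathcal V$ of algebraic sections of $\mathcal E$ that generates all 1-jets at every point.

By resolution of singularities and of indeterminacy, $M$ has a smooth projective compactification $\overline M$ with two properties. Its boundary is a simple normal crossing divisor which is the support of an effective ample divisor. The bundle $\mathcal E$ extends to a bundle generated by $\mathcal V$.

A holomorphic map $g:(\mathbb C^*)^D\to\mathcal V$ defines a section $\sigma_g(z,x)=g(z)(x)$ of $\mathcal E$ over $(\mathbb C^*)^D\times M$. Let $Z_g$ be its zero set.

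Consider Laurent polynomials $g$ with exponents in $[-N,N]^D$. Their sections extend to sections of $\mathcal E\otimes\mathcal O(2N,\dots,2N)$ on $(\mathbb P^1)^D\times\overline M$, and they generate this bundle. Let $\Omega_N$ be the set of such $g$ for which the section is transverse to zero on every stratum of the normal crossing stratification, including the open one. By Bertini's theorem $\Omega_N$ is nonempty and Zariski open, hence dense and connected. For $g\in\Omega_N$, the variety $Z_g$ is smooth and affine of dimension $\ell$, and its closure is a normal crossing compactification.

Let $s$ be a section defining the ample boundary divisor of $\overline M$, and choose a positively curved metric on its line bundle. The function
$$\varphi=-\log\|s\|+\sum_i\log\big(|z_i|+|z_i|^{-1}\big)$$
is exhausting and strictly plurisubharmonic. Near a boundary point of $Z_g$ it has the form $-\sum w_i\log|x_i|+(\text{smooth})$, where $w_i>0$ and the $x_i$ are part of a coordinate system. So it has no critical points near infinity, locally uniformly in $g$ (compare [Se, Lemma 4.3]).

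By Gray stability, a high level set of $\varphi|_{Z_g}$ is a contact manifold over $T^k\times T^D$ that does not depend on $g\in\Omega_N$. It is fillable by the sublevel set. Let $U$ be this manifold for $N=1$.

If $g\in\Omega_1$, then $g(z_1^N,\dots,z_D^N)\in\Omega_N$, because the power map is an unramified cover on each stratum. The pullback of $\varphi$ has the same local form at infinity, and so does its linear interpolation with $\varphi$. Hence the contact manifold associated with $\Omega_N$ is $U^{(N)}$.

**Embedding a filling.** Let $W$ fill $Y$ over $T^k\times T^D$. After adding 1-handles we may assume that $W$ is connected. By [CE], we may realize $W$ as a sublevel set $\{\rho\le0\}$ of an exhausting strictly plurisubharmonic function on a Stein manifold $X$ that retracts onto $W$.

Represent the map to $T^D$ by a proper holomorphic embedding $z:X\to(\mathbb C^*)^D$. By the Oka principle, choose a holomorphic map $f:X\to M$ that represents the map to $T^k$ and satisfies $f^*\mathcal T\cong TX$. Put $\iota=(z,f)$, and let $\mathcal N$ be its normal bundle. Then
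$$\mathcal N\oplus TX\cong f^*TM\oplus\mathcal O^D\cong f^*\mathcal E\oplus TX .$$
The bundles $\mathcal N$ and $f^*\mathcal E$ have the same rank, which exceeds the homotopy dimension of $X$. They are therefore isomorphic topologically, and hence holomorphically. Let $J$ be the resulting surjection from the ambient tangent bundle along $\iota(X)$ onto $f^*\mathcal E$.

We claim that there is a holomorphic $g$ such that $\sigma_g$ vanishes along $\iota(X)$ with derivative $J$. Surjections of vector bundles over $X$ split. So there is a holomorphic $g_0:X\to\mathcal V$ such that each section $g_0(x)$ vanishes at $f(x)$ with derivative $J|_{TM}$. Extend $g_0$ from $z(X)$ to $(\mathbb C^*)^D$ by Theorem B.

The difference $J-d\sigma_{g_0}$ vanishes on $TM$ and on $T\iota(X)$. It therefore factors through the normal bundle of $z(X)$. Lift it to a homomorphism from that bundle to $\mathcal V$. By Theorem B, this lift is the normal derivative of a holomorphic map $g_1:(\mathbb C^*)^D\to\mathcal V$ vanishing on $z(X)$. Then $g=g_0+g_1$ proves the claim.

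**The cobordism.** For a large regular value $R$ we have $Y\preceq\{\varphi\circ\iota=R\}$. To see this, take a regularized maximum of $\rho$ and $h\circ\varphi\circ\iota$. Here $h$ is convex and increasing, chosen so that the second function is much smaller than $\rho$ on $W$ and much larger outside a compact set.

For every large $N$, truncating and perturbing the Laurent series of $g$ gives some $g'\in\Omega_N$ close to $g$ on a given compact set. By transversality, $Z_{g'}\cap\{\varphi\le R\}$ contains, as a union of components, a small perturbation of $\iota(X)\cap\{\varphi\le R\}$. After a small change of $R$, its other components are also Stein domains. Thus
$$Y\ \preceq\ \{\varphi\circ\iota=R\}\ \preceq\ Z_{g'}\cap\{\varphi=R\}\ \preceq\ U^{(N)}.$$
The last cobordism is the part of $Z_{g'}$ between level $R$ and a high level. Each Stein cobordism here becomes Weinstein after making its function Morse. ∎

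## 6. The descent

**Proof of Theorem C.** We induct on $n$, for all $k$ at once.

For $n=0$, let $B$ be the circle with a constant map to $T^k$. Given a Weinstein surface over $T^k$, attach 1-handles to make its boundary connected. The boundary is then null-homologous, so its map to $T^k$ is null-homotopic.

Let $n\ge1$, and take $U$ from Proposition 8. Put $Q_0=U$. For $i=1,\dots,D$, apply Proposition 7 to $Q_{i-1}$, using the $i$-th circle of $T^D$ as the distinguished circle and the remaining factors as the torus $T^{k+D-1}$. Call the resulting manifold $Q_i$. It is fillable over $T^k\times T^D$. Let $C$ be the largest of the $D$ constants.

Suppose $d\mid m$ and $2^j>Cm$. The $i$-th application gives a cobordism over $T^{k+D-1}$. Take its cover of degree $j$ in circles $1,\dots,i-1$ and of degree $m$ in circles $i+1,\dots,D$. The positive end of each such cover is the negative end of the next. Concatenating them gives
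$$U^{(m)}\preceq Q_D^{(j)}\quad\text{over }T^k .$$

The manifold $Q_D$ does not depend on $m$ or $j$. By Proposition 8, fix a multiple $N$ of $d$ with $Q_D\preceq U^{(N)}$ over $T^k\times T^D$. Passing to covers gives $Q_D^{(j)}\preceq U^{(Nj)}$. Hence, for every multiple $m$ of $d$,
$$U^{(m)}\preceq U^{(m')}\ \text{ over }T^k,\qquad m'=N\big(\lfloor\log_2(Cm)\rfloor+1\big).$$

The integer $m'$ is again a multiple of $d$, and there is an $m_0$ such that $m'<m$ whenever $m>m_0$. By descent, every $U^{(m)}$ with $d\mid m$ lies below one of $U^{(1)},\dots,U^{(m_0)}$. These are all fillable, so it lies below
$$B=U^{(1)}\sqcup\dots\sqcup U^{(m_0)} .$$

Finally, let $Y$ be fillable over $T^k$. Give it the constant map to $T^D$. By Proposition 8, $Y\preceq U^{(m)}$ for some multiple $m$ of $d$. So $Y\preceq B$. ∎

**Proof of Theorem A.** Every closed contact manifold is Weinstein cobordant to a Weinstein fillable one. In dimension three this is [EH]. In higher dimensions, [La, Theorem 1.8] gives a common upper bound for the manifold and the standard sphere. Now apply Theorem C with $k=0$, and attach 1-handles to make $B$ connected. ∎

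**Proof of Corollary B.** For (1), attach a cobordism from $\partial W$ to $Y_{\max}$ to the given domain $W$, obtaining a filling $W'$. All handles have index at most $n+1$. Hence $b_{n+1}(W')\ge b_{n+1}(W)$, and $b_i(W')\le b_i(Y_{\max})$ for $i\le n$. Part (2) is immediate.

For (3), choose an open book $(\Sigma_g,\psi)$ of $Y_{\max}$ with $g\ge1$. The boundary twist $t_\partial$ is central and is a positive product of nonseparating twists. By conjugation, any given nonseparating twist can be made its first factor. These twists generate the mapping class group, so $\psi^{-1}t_\partial^{\,s}$ is a positive product of them for large $s$. Legendrian surgery gives
$$Y_{\max}\preceq(\Sigma_g,t_\partial^{\,s})=\Sigma\big(2,\,2g+1,\,(4g+2)s\big).$$
The manifold $\Sigma(p,q,r)$ has an open book whose monodromy is the $r$-th power of the monodromy of $x^p+y^q$, a positive product of twists. By symmetry, raising any of the three exponents gives a Weinstein cobordism. So $Y_{\max}\preceq\Sigma(p,q,r)$ whenever $p,q,r\ge(4g+2)s$. ∎

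## References

[AFRW] R. Andrist, F. Forstnerič, T. Ritter, E. F. Wold, *Proper holomorphic embeddings into Stein manifolds with the density property*, J. Anal. Math. 130 (2016).

[Av] R. Avdek, *Liouville hypersurfaces and connect sum cobordisms*, arXiv:1204.3145.

[BV] R. İ. Baykur, J. Van Horn-Morris, *Families of contact 3-manifolds with arbitrarily large Stein fillings*, arXiv:1208.0528.

[Bo] F. Bourgeois, *Odd dimensional tori are contact manifolds*, Int. Math. Res. Not. (2002).

[BCS] J. Bowden, D. Crowley, A. Stipsicz, *The topology of Stein fillable manifolds in high dimensions II*, Geom. Topol. 19 (2015).

[BCHH] J. Breen, A. Christian, K. Honda, Y. Huang, *Convex hypersurface theory in contact topology*, arXiv:1907.06025.

[BHH] J. Breen, K. Honda, Y. Huang, *The Giroux correspondence in arbitrary dimensions*, arXiv:2307.02317.

[CE] K. Cieliebak, Y. Eliashberg, *From Stein to Weinstein and Back*, AMS, 2012.

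[EM] Y. Eliashberg, E. Murphy, *Making cobordisms symplectic*, J. Amer. Math. Soc. 36 (2023).

[EH] J. Etnyre, K. Honda, *On symplectic cobordisms*, Math. Ann. 323 (2002).

[Fo] F. Forstnerič, *Stein Manifolds and Holomorphic Mappings*, 2nd ed., Springer, 2017.

[Ko] D. Kotschick, *Stable length in stable groups*, Adv. Stud. Pure Math. 52 (2008).

[La] O. Lazarev, *Maximal contact and symplectic structures*, arXiv:1810.11728.

[MZ] A. Moreno, Z. Zhou, *A landscape of contact manifolds via rational SFT*, arXiv:2012.04182.

[Ob] T. Oba, *Higher-dimensional contact manifolds with infinitely many Stein fillings*, Trans. Amer. Math. Soc. 370 (2018).

[Se] P. Seidel, *A biased view of symplectic cohomology*, Current Developments in Mathematics 2006.

[Va] D. Varolin, *The density property for complex manifolds and geometric structures*, J. Geom. Anal. 11 (2001).

[Zh] Z. Zhou, *A note on contact manifolds with infinite fillings*, 2023.
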